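\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{ass}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbG}{\mathbb G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\xd}{x^\dagger}
\newcommand{\xo}{x^\circ}

\begin{document}

\begin{center}
{\Large\bf Bayesian inversion for Darcy flow in almost linear time}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the cost of sampling the posterior of a nonlinear elliptic inverse problem when the
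amount of data and the number of unknowns grow together. Multilevel and multi-index sequential
Monte Carlo attain the canonical complexity MSE$^{-1}$, but their constants are not controlled
in this regime. The guarantees which do cover it are polynomial, and require smooth priors.
We show that a posterior sample can cost essentially as little as one forward solve.
The model is periodic Darcy flow in dimension $D\ge2$, observed in finitely many experiments,
with a log-normal Mat\'ern prior of smoothness $\nu>0$. The experiments must satisfy a stability
condition, for which three suffice in the plane. For data drawn from the model, and from a cold
start, our algorithm attains any inverse polynomial accuracy in total variation in
$N^{1+\omega}$ operations. Here $N$ is the size of the input and output, $\omega>0$ is arbitrary,
and the cost of solving the PDE is included. This holds for pressure data when $\nu\ge1$, and for
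pressure gradient data for every $\nu>0$. For pressures measured at $n$ grid points, and every
$\nu>0$, sampling at the statistical resolution takes one fast Fourier transform and $o(n)$
further operations.
\end{abstract}

\section{Introduction}

Multilevel and multi-index Monte Carlo \cite{Giles,MIMC} aim to estimate an expectation for a
discretized model as cheaply as if exact samples were available. In Bayesian inverse problems
\cite{Stuart} the expectation is taken under a posterior
\[
\pi(dx\,|\,Y)\propto\exp\Big(-\frac n2\|Y-\mathcal G(x)\|^2\Big)\pi_0(dx),
\]
where $\pi_0$ is the prior, $\mathcal G$ involves the solution of a partial differential equation
(PDE), and $n$ measures the amount of data. Sequential Monte Carlo (SMC) samplers \cite{DDJ} were
combined with the multilevel idea in \cite{MLSMC}. Law, Walton, Yang and Jasra \cite{LWYJ} then
proved that a multi-index SMC ratio estimator attains mean square error (MSE) $\varepsilon^2$ at
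cost $C\varepsilon^{-2}$.

Their reason for preferring SMC to importance sampling is the size of $C$ when the data are
informative. Their theorem does not quantify this advantage. The constant is obtained from
pointwise bounds on the likelihood, and these deteriorate exponentially with $n$. The question
left open is therefore the cost of one effectively independent posterior sample when $n$ is
large. Ideally it would be the cost of one forward solve.

Function space Markov chains are robust to the discretization at fixed $n$ \cite{HSV}, and methods
based on the Laplace approximation are robust to $n$ in fixed dimension \cite{SSW}. When a whole
field is inferred, however, the number of directions informed by the data grows like a power of
$n$. Polynomial time guarantees in this regime begin with the work of Nickl and Wang \cite{NW} on
the Schr\"odinger equation; see also \cite{Alt,BN,CN}. For Darcy flow, Nickl \cite{Nickl} obtained
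such a guarantee from a warm start, for very smooth coefficients. Wang \cite{Wang} recently
supplied the initialization, by means of a point estimator of cost $o(n^2)$. To our knowledge, no
almost linear bound for posterior sampling is known in any of these nonlinear models.

The present work proves such bounds for periodic Darcy flow with several experiments. Let $N$ be
the size of the discretized problem, $\nu$ the Mat\'ern smoothness of the prior, and $K_n$ the
frequency up to which the data are more informative than the prior. Theorem \ref{thm:main} gives
the following costs for one sample with total variation error $n^{-A}$, for any $A,\omega>0$.
\begin{center}
\begin{tabular}{lll}
data & prior & operations\\ \hline
pressure & $\nu\ge1$ & $N^{1+\omega}$\\
pressure gradient & $\nu>0$ & $N^{1+\omega}$\\
pressure & $0<\nu<1$ & $N^{1+\omega}K_n^{2(1-\nu)}$
\end{tabular}
\end{center}
The exponent in the first two rows is optimal. We do not know whether the extra factor in the last
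row can be removed. Even with it, sampling at resolution $K_n$ is cheaper than reading $n$ point
observations (Corollary \ref{cor:reg}). For the exponential covariance in the plane it costs
$n^{3/5+\omega}$.

Our setting differs from that of \cite{Nickl,Wang}, who treat a single Dirichlet experiment and a
fixed true coefficient. We use several periodic experiments, and the guarantee is on average over
data drawn from the Bayesian model. The results are asymptotic, and we make no claim about the
size of the constants.

The proof has three parts.
\begin{enumerate}
\item The posterior is shown to be very close to a strongly log-concave measure, however rough the
prior. Log-concave surrogates were introduced in \cite{NW}, where they are built from convexity on
a small ball. We instead split the misfit into frequency bands and apply a loss of Huber type
\cite{Huber} in each band. The surrogate then agrees with the negative log-posterior wherever the
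residual looks like noise, and that set need not be convex.
\item The surrogate is sampled with a number of gradient evaluations that is almost independent of
the dimension. We use Hamiltonian Monte Carlo with collocation, which goes back to \cite{LSV}; see
\cite{MS,MV} for related high order and maximum norm conditions. Recent general results need
$\widetilde O(d^{1/5})$ gradients \cite{CCLZ}, or $d^{\omega}$ gradients with unrestricted
computation between them \cite{OAI}. Neither gives almost linear running time. As in \cite{AW,OAI},
we control high derivatives by repeated use of a Poincar\'e inequality.
\item The noise level and the resolution of the data are refined together, as in \cite{LPU}. One
particle suffices, and no weights are needed. The analysis rests on the exchangeability of the true
coefficient with a posterior draw, often called the Nishimori identity \cite{ZK}.
\end{enumerate}

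Section \ref{sec:problem} describes the inverse problem, and Section \ref{sec:comp} the log-concave
sampler. Section \ref{sec:method} contains the method and the main results. Section \ref{sec:proofs}
analyses a single level. The remaining proofs are in the appendices.

\section{Motivating Problem}\label{sec:problem}

\subsection{Elliptic partial differential equation}

Let $\bbT=\bbR^D/\mathbb Z^D$ with $D\ge2$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for
the norm and pairing of $L^2(\bbT)$, for scalar and vector fields alike. An \emph{experiment}
consists of a mean gradient $E_i\in\bbR^D$ and a source $\mathsf f_i=\nabla\cdot F_i$, where $F_i$
is a trigonometric polynomial field. We fix $m$ experiments. Given a log-permeability
$x:\bbT\to\bbR$, the pressures $u(x)=(u_i(x))_{i\le m}$ solve
\begin{equation}\label{eq:pde}
-\nabla\cdot\big(e^x(E_i+\nabla u_i(x))\big)=\mathsf f_i\quad\text{on }\bbT,
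\qquad\int_\bbT u_i(x)=0 .
\end{equation}
Put $g_i(x)=E_i+\nabla u_i(x)$ and $g=(g_i)_{i\le m}$. Operators act on such tuples entry by entry.
Let $\Gamma=\nabla\Delta^{-1}\nabla\cdot$ be the orthogonal projection onto gradients. Then
\eqref{eq:pde} reads $\Gamma(e^xg(x)+F)=0$.

For a vector field $G$ let $\cS_xG=\nabla w$, where $-\nabla\cdot(e^x\nabla w)=\nabla\cdot G$.
Thus $g(x)=E+\cS_x(e^xE+F)$. The operator $\cS_x$ is symmetric. Let $0<t<1$. By the energy and
Schauder estimates \cite[Chapter 8]{GT}, $\cS_x$ is bounded on $L^2$ and on $C^t$, uniformly for $x$
in bounded subsets of $C^t$. We have
\begin{equation}\label{eq:res}
\cS_{x'}-\cS_x=\cS_x(e^{x'}-e^x)\cS_{x'} .
\end{equation}
By a Neumann series, $\cS_x$ and $g(x)$ therefore extend holomorphically, with the same kind of
bounds, to complex $C^t$ balls whose radius is uniform on bounded sets. Differentiation gives
\begin{equation}\label{eq:der}
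\begin{aligned}
\mathrm Dg(x)\xi&=\cS_x\big(e^x\xi g(x)\big),\\
\mathrm D^2g(x)[\xi,\xi']&=\cS_x\big(e^x\{\xi\xi'g(x)+\xi\,\mathrm Dg(x)\xi'
+\xi'\,\mathrm Dg(x)\xi\}\big).
\end{aligned}
\end{equation}

\subsection{A Bayesian inverse problem}

Let $V_k$ be the space of real trigonometric polynomials of degree at most $k$ in each variable,
and let $\Pi_k$ be the orthogonal projection onto it. Fix $\nu>0$ and put
\[
s=\nu+D/2,\qquad\bar\nu=\min\{\nu,1\},\qquad\|x\|_s=\|(1-\Delta)^{s/2}x\| .
\]
The Mat\'ern field is $X\sim N(0,(1-\Delta)^{-s})$. The prior $\pi_0$ is the law of $\Pi_MX$, which
has density proportional to $\exp(-\frac12\|x\|_s^2)$ on $V_M$. The true coefficient is
$\xd\sim\pi_0$, and we observe one of
\begin{align*}
\textsf{(pressure)}\qquad&Y=\Pi_Lu(\xd)+n^{-1/2}W,&K_n&=n^{1/(2s+2)},\\
\textsf{(gradient)}\qquad&Y=\Pi_L\nabla u(\xd)+n^{-1/2}W,&K_n&=n^{1/(2s)} .
\end{align*}
Here $W$ is an independent standard Gaussian vector. It takes values in the mean zero part of
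$V_L^m$ in the first case, and in $V_L^{mD}$ in the second. The posterior $\pi(\cdot|Y)$ is defined
with the exact solution of \eqref{eq:pde}. The size of the problem is $N=\max\{M,L\}^D$.

\begin{ass}\label{ass:res}
There is a fixed $\varrho>1$ with $K_n\le M,L\le K_n^\varrho$. It satisfies
$(\varrho-1)(D-2)<2\nu$ for pressure data, and $(\varrho-1)D<2\nu$ for gradient data.
\end{ass}

Let $t_0=\bar\nu/2$. For $R\ge1$ define
\[
\Theta_R=\big\{x:\ \|x\|_{C^{t_0}}\le R,\ \text{ and }\ \|h\|\le R\,\|\Gamma(hg(x))\|
\text{ for all }h\in L^2(\bbT)\big\}.
\]
We call $x$ \emph{stable} if it belongs to some $\Theta_R$. This says that the linearized problem is
Lipschitz stable from $\nabla u$ to $x$. The map $g$ is Lipschitz from bounded subsets of $C^{t_0}$
to $L^\infty$, so there is $c_R>0$ such that
\begin{equation}\label{eq:open}
x\in\Theta_R,\quad\|x'-x\|_{C^{t_0}}\le c_R\qquad\Longrightarrow\qquad x'\in\Theta_{2R}.
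\end{equation}
The next proposition is proved in Appendix \ref{app:stab}.

\begin{prop}\label{prop:stab}
(a) Let $D=2$. Take the three experiments $(E,\mathsf f)=(e_1,0),(e_2,0),(0,\mathsf f)$, where
$e_1,e_2$ is the standard basis and $\mathsf f\ne0$. Then every $x\in C^{t_0}$ is stable.

(b) Let $D\ge2$ and $E_i=0$, and let $\mathsf f_1,\mathsf f_2,\dots$ list the nonconstant real
Fourier modes. Then every $x\in C^{t_0}$ is stable for all sufficiently large $m$.
\end{prop}

Let $p_0=\bbP(X\text{ is not stable})$. Then $p_0=0$ in case (a), and $p_0\to0$ as $m\to\infty$ in
case (b). Almost surely $\Pi_MX\to X$ in $C^{t_0}$, so \eqref{eq:open} gives
\begin{equation}\label{eq:p0}
\lim_{R\to\infty}\limsup_{n\to\infty}\bbP(\xd\notin\Theta_R)\le p_0 .
\end{equation}

\section{Computational Methodology}\label{sec:comp}

\subsection{Conventions}

Arithmetic on real numbers, elementary functions and standard Gaussian draws have unit cost.
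All statements concern large $n$. Constants may depend on the model, on $R$ and on the fixed
parameters of the algorithms, but not on $n,M,L$.

A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. We write $a\lesssim b$ for
$a\le Cb$. We write $a\prec b$ if, for every $\gamma>0$, we have $a\le n^\gamma b$ for large $n$.
For random quantities this is required outside an event of negligible probability. The algorithms
use a margin
\[
\beta=n^\eta,\qquad\eta>0\text{ small and fixed},
\]
which absorbs unknown constants. In particular $a\prec b$ implies $a\le\beta b$.

Let $\bbG_k$ be the uniform grid with $2k+1$ points in each direction. Let $\|\cdot\|_{\bbG_k}$ be
the maximum norm on it, and $I_k$ the interpolation operator from $\bbG_k$ to $V_k$. We use the
following standard facts for $k\le n^C$.
\begin{itemize}
\item For $\phi,\psi\in V_k$, the pairing $\langle\phi,\psi\rangle$ is the average of $\phi\psi$
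over $\bbG_k$.
\item The norm of $\Pi_k$ on $L^\infty$ is $\prec1$. So are the norms of $I_k$ into $L^\infty$ and
into $L^1$, when $\bbG_k$ carries the uniform probability measure.
\item The inequalities of Bernstein and Jackson hold. In particular
$\|\phi\|_{C^t}\lesssim k^t\|\phi\|_\infty$ on $V_k$.
\item A centred Gaussian element of $V_k$ with pointwise standard deviation at most $a$ has
maximum norm $\prec a$.
\end{itemize}
In particular $x\sim\pi_0$ satisfies
\begin{equation}\label{eq:prior}
\|x-\Pi_kx\|_\infty\prec k^{-\nu},\qquad\|\nabla\Pi_kx\|_\infty\prec k^{1-\bar\nu}.
\end{equation}
If a probability measure is proportional to $e^{-\Phi}$ with $\nabla^2\Phi\ge I$, it satisfies a
logarithmic Sobolev inequality. Lipschitz functions then have Gaussian concentration, and \cite{AS}
\begin{equation}\label{eq:poin}
\|f-\bbE f\|_{L^q}\le C\sqrt q\,\|\nabla f\|_{L^q},\qquad q\ge2,
\end{equation}
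with an absolute constant $C$.

\subsection{Hamiltonian Monte Carlo with collocation}

We consider a target $\mu\propto e^{-\Phi}$ on $\bbR^d$.

\begin{ass}\label{ass:hmc}
The numbers $d$, $\kappa$ and $|\arg\min\Phi|$ are at most $n^C$, and the following hold.
\begin{itemize}
\item[(a)] $\Phi\in C^2$ and $I\le\nabla^2\Phi\le\kappa I$.
\item[(b)] There are a closed set $\cA'$ and an open set $\cA$ such that $1-\mu(\cA')$ is negligible
and $\mathrm{dist}(\cA',\cA^c)\ge n^{-C}$.
\item[(c)] $\Phi$ is smooth on $\cA$. There is a set $\Lambda$ of at most $n^C$ vectors of length at
most one such that, with $|w|_\Lambda=\max_{l\in\Lambda}|l\cdot w|$,
\[
\big\|\mathrm D^k(\nabla^2\Phi)(\theta)[w_1,\dots,w_k]\big\|_{\rm op}
\le C_k\,\kappa\prod_{i=1}^k|w_i|_\Lambda,\qquad\theta\in\cA,\ k\ge1 .
\]
\item[(d)] $\nabla\Phi(\theta)$ can be evaluated with an error at most a negligible multiple of
$1+|\theta|$.
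\end{itemize}
\end{ass}

Fix an integer $p$. Let $t_1,\dots,t_p$ be the Gauss--Legendre nodes in $(0,1)$ and
$\phi_1,\dots,\phi_p$ their Lagrange polynomials. Put
\[
\alpha_{ik}=\int_0^{t_i}(t_i-t)\phi_k(t)\,dt,\qquad\alpha_k=\int_0^1(1-t)\phi_k(t)\,dt .
\]
Gauss quadrature computes the second integral exactly, so $\alpha_k>0$. Also
$\sum_k\alpha_k=\frac12$.

\begin{algorithm}[h]
\caption{Sampler for $\mu$ with accuracy $n^{-A}$}\label{alg:hmc}
Let $\mathsf F=\kappa^{-1}\nabla\Phi$, $\tau=\beta^{-1/3}$ and $\theta=0$.
Repeat the following $\lceil\kappa\beta\rceil$ times.
\begin{itemize}
\item[(i)] Draw $v\sim N(0,I)$.
\item[(ii)] Starting from $\theta_i=\theta$, perform $p$ fixed point iterations for
\[
\theta_i=\theta+t_i\tau\kappa^{-1/2}v-\tau^2\sum_k\alpha_{ik}\mathsf F(\theta_k),
\qquad i=1,\dots,p .
\]
\item[(iii)] Replace $\theta$ by
$\theta^+=\theta+\tau\kappa^{-1/2}v-\tau^2\sum_k\alpha_k\mathsf F(\theta_k)$.
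\end{itemize}
Return $\theta+\varsigma v'$, where $v'\sim N(0,I)$ and $\varsigma=n^{-A}/(d\sqrt\kappa)$.
\end{algorithm}

\begin{theorem}\label{thm:hmc}
Suppose Assumption \ref{ass:hmc} holds. For every $A>0$ there is $p$ such that the law of the output
of Algorithm \ref{alg:hmc} is within $O(n^{-A})$ of $\mu$ in total variation. The algorithm uses
$O(\kappa\beta)$ gradient evaluations and $O(d\kappa\beta)$ other operations.
\end{theorem}

The proof is in Appendix \ref{app:hmc}.

\section{A multilevel posterior sampler}\label{sec:method}

We describe and analyse the method for pressure data. Gradient data are simpler, and the changes
are given in subsection \ref{sec:grad}.

\subsection{Formulation}

\subsubsection{Levels}

Fix an integer $J\ge3$. For $j=1,\dots,J$ put $K^{(j)}=K_n^{j/J}$ and $\sigma_j=(K^{(j)})^{-s-1}$.
Let $\ell_j=\lceil K^{(j)}\rceil$ for $j<J$, and $\ell_J=L$. We degrade the data by setting $Y_J=Y$
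and
\begin{equation}\label{eq:degrade}
Y_j=\Pi_{\ell_j}Y_{j+1}+(\sigma_j^2-\sigma_{j+1}^2)^{1/2}W_j',
\end{equation}
with independent standard Gaussian vectors $W_j'$. Then $Y_j$ is an observation of
$\Pi_{\ell_j}u(\xd)$ with noise level $\sigma_j$, and $\xd,Y_J,\dots,Y_1$ is a Markov chain. Put
\[
\delta_1=\beta\,(K^{(1)})^{-t_0^2/D},\qquad
\delta_j=\beta\,(K^{(j-1)})^{-\bar\nu}\quad(j\ge2).
\]
When one level is under discussion we drop the index $j$. Given $J$, we take $\eta$ so small that
every level satisfies
\begin{equation}\label{eq:level}
K\le\ell,\qquad(\ell/K)^{D/2-1}\le\beta^{-2}K^\nu,\qquad
\beta K^{-\bar\nu}\le\delta\le\beta^{-2}.
\end{equation}
This is possible by Assumption \ref{ass:res}. We say that $\xo\in V_M$ is a \emph{pilot for} $x$ at
this level if
\[
\|\xo-x\|_\infty\le\delta,\qquad\|\nabla\xo\|_\infty\le K\delta .
\]

The first pilot comes from the equation error method \cite{KL}, which is also the basis of the
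initialization in \cite{Wang}. With $\hat g=E+\nabla Y_1$ and $k_1=\lceil(K^{(1)})^{t_0/D}\rceil$, let
\begin{equation}\label{eq:pilot}
\hat a=\mathop{\arg\min}_{a\in V_{\ell_1}}\|\Gamma(a\hat g+F)\|,\qquad
\xo_1=I_{k_1}\log(\Pi_{k_1}\hat a).
\end{equation}
If the minimizer is not unique or the logarithm is undefined, set $\xo_1=0$.

\subsubsection{A convex surrogate}

Fix a level, its data $Y$, and $\xo\in V_M$. The negative log-posterior is
\[
U(x)=\tfrac12\|x\|_s^2+\tfrac12\langle\mathsf e(x),P\mathsf e(x)\rangle,\qquad
\mathsf e(x)=\nabla(\Pi_\ell u(x)-Y),\quad P=\sigma^{-2}(-\Delta)^{-1}.
\]
Write $h=x-\xo$ and $T=\mathrm Dg(\xo)$. Then $\mathsf e(x)=\rho(h)+r(h)$, where
\[
\rho(h)=\mathsf e(\xo)+\Pi_\ell Th,\qquad r(h)=\Pi_\ell\big(g(\xo+h)-g(\xo)-Th\big).
\]
Define
\[
\lambda=K^{2s}=(\sigma K)^{-2},\qquad k_0=\beta K\delta,\qquad b=\lambda/\beta .
\]
By \eqref{eq:level}, $\beta^2\le k_0\le K/\beta$. Let $i_*=\lceil\log_2k_0\rceil$. Put
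$\mu_i=2^{-i}k_0$ for $0\le i<i_*$, and $\mu_{i_*}=0$. We split $P=P_0+\sum_{i=1}^{i_*}B_i^2$, with
\[
P_0=\sigma^{-2}(k_0^2-\Delta)^{-1},\qquad
B_i=\sigma^{-1}(\mu_{i-1}^2-\mu_i^2)^{1/2}(\mu_i^2-\Delta)^{-1/2}(\mu_{i-1}^2-\Delta)^{-1/2}.
\]
These operators are taken to be zero on constants. For $\mu>0$ the kernel of
$(\mu^2-\Delta)^{-1/2}$ is positive and has mass $1/\mu$. Moreover $(-\Delta)^{-1/2}$ is bounded on
the mean zero part of $L^\infty$. Hence, both on $L^2$ and on $L^\infty$,
\begin{equation}\label{eq:mult}
\|P\|\lesssim\sigma^{-2},\qquad\|P_0\|\lesssim\lambda(\beta\delta)^{-2},\qquad
\|B_i\|\lesssim b/c_i,\quad\text{where }c_i=\sigma\mu_{i-1}b .
\end{equation}

Fix an odd, bounded, piecewise polynomial $\chi\in C^2(\bbR)$ with $0\le\chi'\le1$ and $\chi(t)=t$ on
$[-1,1]$. For a field $\phi$ define, component by component, the clipped field and the Huber loss
\[
[\phi]_{c,k}=I_k\big(c\chi(\phi/c)\big),\qquad
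H_c(\phi)=\frac1{|\bbG_\ell|}\sum_{z\in\bbG_\ell}\int_0^{\phi(z)}c\chi(t/c)\,dt .
\]
The loss is summed over the components. With $\bar r(h)=r([h]_{4\delta,M})$, the surrogate is
\begin{equation}\label{eq:sur}
\widetilde U(x)=\tfrac12\|x\|_s^2+\tfrac12\langle\rho,P_0\rho\rangle
+\langle[P_0\rho]_{b,\ell},\bar r\rangle+\tfrac12\langle\bar r,P_0\bar r\rangle
+\sum_{i=1}^{i_*}H_{c_i}\big(B_i(\rho+\bar r)\big).
\end{equation}
Let $\widetilde\pi\propto e^{-\widetilde U}$, and put
\[
\mathsf G(x)=\max\Big\{\frac{\|h\|_{\bbG_M}}{4\delta},\ \frac{\|P_0\rho\|_{\bbG_\ell}}{b},\
\max_i\frac{\|B_i(\rho+\bar r)\|_{\bbG_\ell}}{c_i}\Big\}.
\]
Let $\cA=\{\mathsf G<1\}$ and $\cA'=\{\mathsf G\le\frac12\}$. Nothing is clipped on $\cA$, so
$\widetilde U=U$ there.

We precondition with the quadratic form
\[
Q(\xi)=\|\xi\|_s^2+\sigma^{-2}\|\xi\|_-^2,\qquad\|\xi\|_-=\|(k_0^2-\Delta)^{-1/2}\xi\| ,
\]
which is diagonal in the Fourier basis. Let $\theta$ be the vector of Fourier coefficients of $h$,
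rescaled so that $|\theta|^2=Q(h)/\beta$. Put $\Phi(\theta)=\widetilde U(x)$ and
$\kappa=\beta^2k_0^2$.

\begin{algorithm}[h]
\caption{Multilevel posterior sampler}\label{alg:main}
Generate $Y_{J-1},\dots,Y_1$ by \eqref{eq:degrade} and compute $\xo_1$ by \eqref{eq:pilot}.
For $j=1,\dots,J$:
\begin{itemize}
\item[(i)] Apply Algorithm \ref{alg:hmc} to the potential $\Phi$ built from $(Y_j,\xo_j)$, and let
$\hat x_j\in V_M$ be the resulting field.
\item[(ii)] If $j<J$, set $\xo_{j+1}=\Pi_{\ell_j}\hat x_j$.
\end{itemize}
Return $\hat x=\hat x_J$.
\end{algorithm}

\subsection{Main result}

The analysis of a single level is summarized by the following deterministic statement.

\begin{theorem}\label{thm:level}
Fix $R$, a level and a negligible sequence $\epsilon_n$. Suppose that $\xo$ is a pilot for some
element of $\Theta_R\cap V_M$, and that $\pi(\cA'|Y)\ge1-\epsilon_n$. Then the following hold,
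uniformly over such pairs $(Y,\xo)$.
\begin{itemize}
\item[(i)] $\|\pi(\cdot|Y)-\widetilde\pi\|_\TV$ is negligible.
\item[(ii)] Independent draws $x,x'$ from $\pi(\cdot|Y)$ satisfy $\|x-x'\|_\infty\prec K^{-\nu}$.
\item[(iii)] $\Phi$ satisfies Assumption \ref{ass:hmc}, and one gradient evaluation costs
$O(N\beta^{D+2})$.
\end{itemize}
\end{theorem}

It is proved in Section \ref{sec:proofs}. We can now state the main theorem.

\begin{theorem}\label{thm:main}
Let $D\ge2$ and $\nu>0$, and suppose Assumption \ref{ass:res} holds. Put $\vartheta=2(1-\bar\nu)$ for
pressure data and $\vartheta=0$ for gradient data. For any $\omega,A>0$ one can choose $J,\eta,p$ so
that Algorithm \ref{alg:main} always terminates after
\[
O\big(NK_n^{\vartheta}\,n^\omega\big)
\]
operations and, for every $R$,
\[
\bbE\Big[\mathbf 1\{\xd\in\Theta_R\}\,\big\|\mathrm{Law}(\hat x\,|\,Y)-\pi(\cdot|Y)\big\|_\TV\Big]
=O(n^{-A}).
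\]
The algorithm does not depend on $R$.
\end{theorem}

Since $n\le N^C$, the factor $n^\omega$ can be replaced by $N^\omega$. The proof uses Lemmas
\ref{lem:pilot}--\ref{lem:swap}, which follow it.

\begin{proof}
Consider first the ideal algorithm, in which $\hat x_j$ is replaced by an exact draw
$x_j\sim\pi(\cdot|Y_j)$, using fresh randomness. Given $(Y_j,\xo_j)$, the fields $\xd$ and $x_j$ are
independent draws from $\pi(\cdot|Y_j)$. We prove by induction that, for every $R$,
\begin{equation}\label{eq:ind}
\bbP\big(\xd\in\Theta_R,\ \xo_j\text{ is not a pilot for }\xd\big)\quad\text{is negligible.}
\end{equation}
For $j=1$ this is Lemma \ref{lem:pilot}. Assume it holds at level $j$. Exchanging $\xd$ and $x_j$
gives
\begin{align*}
\bbE\big[\mathbf 1\{\xd\in\Theta_R\}\,(1-\pi(\cA'|Y_j))\big]
&=\bbP(\xd\in\Theta_R,\ x_j\notin\cA')\\
&\le\bbP(\xd\in\Theta_R,\ x_j\notin\Theta_{2R})+\bbP(\xd\in\Theta_{2R},\ \xd\notin\cA').
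\end{align*}
The first term is negligible by Lemma \ref{lem:swap}. The second is negligible by \eqref{eq:ind} for
$2R$ and Lemma \ref{lem:typ}. Denote their sum by $\epsilon_n^2$.

Let $\mathcal E_j$ be the event that $(Y_j,\xo_j)$ satisfies the hypotheses of Theorem
\ref{thm:level}. By Markov's inequality and \eqref{eq:ind},
\begin{equation}\label{eq:good}
\bbP(\xd\in\Theta_R,\ \mathcal E_j^c)\quad\text{is negligible.}
\end{equation}
The event $\mathcal E_j$ depends only on $(Y_j,\xo_j)$. On it, Theorem \ref{thm:level}(ii) gives
$\|x_j-\xd\|_\infty\prec(K^{(j)})^{-\nu}$. The marginal law of $x_j$ is $\pi_0$, so
\eqref{eq:prior} applies to $x_j$. For $j<J$ we conclude that, on $\mathcal E_j$,
\[
\|\xo_{j+1}-\xd\|_\infty\prec(K^{(j)})^{-\nu},\qquad
\|\nabla\xo_{j+1}\|_\infty\prec(K^{(j)})^{1-\bar\nu}.
\]
This proves \eqref{eq:ind} at level $j+1$.

Now couple the actual and the ideal algorithm. Use the same degraded data, and an optimal coupling
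of $\hat x_j$ and $x_j$ as long as the pilots agree. On $\mathcal E_j$ this coupling fails with
probability $O(n^{-A})$, by Theorems \ref{thm:hmc} and \ref{thm:level}. Hence \eqref{eq:good} gives
$\bbP(\xd\in\Theta_R,\ \hat x\ne x_J)=O(n^{-A})$. Given $Y$, the coupling is independent of $\xd$ and
$x_J\sim\pi(\cdot|Y)$. The error bound follows.

The least squares problem \eqref{eq:pilot} costs $O((K^{(1)})^{3D})=O(N)$. Each level uses
$O(\kappa\beta)$ gradients, and
\[
\kappa\beta=\beta^5K^2\delta^2\le\beta^7K_n^{2/J}K_n^{2(1-\bar\nu)}.
\]
The total cost is $O(N\beta^{D+9}K_n^{2/J+\vartheta})$. Choose $J$ large, then $\eta$ small, and
then $p$.
\end{proof}

\begin{lem}\label{lem:pilot}
Statement \eqref{eq:ind} holds for $j=1$.
\end{lem}

\begin{proof}
Let $K=K^{(1)}$, $\xd\in\Theta_R$ and $a^\dagger=e^{\xd}$. The fields $a^\dagger$ and $g(\xd)$ are
bounded in $C^{t_0}$. The noise in $\hat g$ has maximum norm $\prec\sigma_1K^{1+D/2}=K^{-\nu}$.
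Hence $\|\hat g-g(\xd)\|_\infty\prec K^{-t_0}$, and so $\|h\|\le2R\|\Gamma(h\hat g)\|$ for all $h$.

Since $\Gamma(a^\dagger g(\xd)+F)=0$, the objective in \eqref{eq:pilot} is $\prec K^{-t_0}$ at
$\Pi_{\ell_1}a^\dagger$. It follows that $\|\hat a-a^\dagger\|\prec K^{-t_0}$, and
\[
\|\Pi_{k_1}\hat a-a^\dagger\|_\infty\prec k_1^{D/2}K^{-t_0}+k_1^{-t_0}\lesssim K^{-t_0^2/D}.
\]
As $a^\dagger\ge e^{-R}$ and $\|I_{k_1}\xd-\xd\|_\infty\prec k_1^{-t_0}$, the same bound holds for
$\|\xo_1-\xd\|_\infty$. Finally $\|\nabla\xo_1\|_\infty\lesssim k_1\lesssim K^{1/4}$, which is
$o(K\delta_1)$.
\end{proof}

\begin{lem}\label{lem:typ}
At each level, the probability that $\xd\in\Theta_R$, that $\xo$ is a pilot for $\xd$, and that
$\xd\notin\cA'$ is negligible.
\end{lem}

\begin{proof}
At $x=\xd$ we have $\|h\|_\infty\le\delta$. Thus $\bar r=r$ and
$\rho+\bar r=\mathsf e(\xd)=-\sigma\nabla W$, where $W$ is the standardized noise of the level. We use
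$\sum_{0<|k|_\infty\le\ell}|k|^{-2}\prec\ell^{D-2}$ and, from \eqref{eq:level},
\begin{equation}\label{eq:noise}
\sigma^{-1}\ell^{D/2-1}=\lambda K^{-\nu}(\ell/K)^{D/2-1}\le b/\beta .
\end{equation}
The symbols of $\sigma P_0\nabla$ and $\sigma B_i\nabla$ are at most $\sigma^{-1}/|k|$ and
$\mu_{i-1}/|k|$ in modulus. Therefore
\[
\|P_0\mathsf e(\xd)\|_\infty\prec b/\beta,\qquad\|B_i\mathsf e(\xd)\|_\infty\prec c_i/\beta .
\]
Lemma \ref{lem:pde} and \eqref{eq:mult} give $\|P_0r\|_\infty\prec\lambda\beta^{-2}=b/\beta$. Hence
$\mathsf G(\xd)\le\frac12$.
\end{proof}

\begin{lem}\label{lem:swap}
In the ideal algorithm, $\bbP(\xd\in\Theta_R,\ x_j\notin\Theta_{2R})$ is negligible.
\end{lem}

\begin{proof}
Fix $t\in(t_0,\bar\nu)$ and let $K=K^{(1)}$. The mean of $\|\xd\|_{C^t}$ is bounded uniformly in $M$.
By Gaussian concentration, $\|\xd\|_{C^t}\le(\log n)^{3/4}$ outside an event of negligible
probability. On that event's complement $e^{\|\xd\|_\infty}\prec1$.

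The energy estimate for the difference of \eqref{eq:pde} and its translate gives
$\|g(\xd)(\cdot+z)-g(\xd)\|\prec|z|^t$. Jackson's inequality and the bound on the noise in
$\hat g$ then yield $\|\hat g-g(\xd)\|\prec K^{-t}$. The pairs $(x_j,Y_1)$ and $(\xd,Y_1)$ have the
same law, so these bounds hold for $x_j$ as well. In particular $\|g(x_j)-g(\xd)\|\prec K^{-t}$.

Subtracting the two equations \eqref{eq:pde} gives
\[
\Gamma\big((e^{x_j}-e^{\xd})g(\xd)\big)=\Gamma\big(e^{x_j}(g(\xd)-g(x_j))\big).
\]
If $\xd\in\Theta_R$, this implies $\|x_j-\xd\|\prec K^{-t}$. Interpolation with the $C^t$ bounds gives
$\|x_j-\xd\|_{C^{t_0}}\le n^{-c}$ for some $c>0$. Now apply \eqref{eq:open}.
\end{proof}

\begin{rem}[Posterior expectations]
Let $|\varphi|\le1$ and $n^{-A/2}\le\varepsilon\le1$. Average $\varphi(\hat x)$ over
$\lceil\varepsilon^{-2}\rceil$ independent runs. Given $Y$, the variance is at most $\varepsilon^2$
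and the bias is at most twice the total variation error. On $\{\xd\in\Theta_R\}$ the MSE is therefore
$O(\varepsilon^2)$, at cost $O(NK_n^\vartheta n^\omega\varepsilon^{-2})$. When $\vartheta=0$, the
constant in the canonical complexity is the cost of one forward solve, up to $n^\omega$.
\end{rem}

The next result concerns point observations. It is proved in Appendix \ref{app:reg}.

\begin{cor}\label{cor:reg}
Let $z_1,\dots,z_n$ be a uniform grid in $\bbT$. Observe $y_{ik}=u_i(\xd)(z_k)+w_{ik}$, with
independent standard normal errors $w_{ik}$. Suppose that either
\begin{itemize}
\item[(a)] $D\ge2$, $\nu>0$, and the prior is the law of $\Pi_MX$ with
$M=\lceil n^{1/(2s+2)}\rceil$; or
\item[(b)] $D\in\{2,3\}$, $\nu>1$, and the prior is the law of $X$, with no truncation.
\end{itemize}
Then, after one fast Fourier transform of the data, $o(n)$ operations produce $\hat x$ with
\[
\limsup_{n\to\infty}\bbE\,\|\mathrm{Law}(\hat x\,|\,y)-\pi(\cdot|y)\|_\TV\le p_0 .
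\]
In case (b) the algorithm returns finitely many Fourier coefficients of $\hat x$, and the others are
independent draws from the prior. For the three planar experiments of Proposition \ref{prop:stab},
the limit is zero.
\end{cor}

\section{Proofs relating to Theorem \ref{thm:level}}\label{sec:proofs}

Throughout this section $\xo$ is a pilot for some $\bar x\in\Theta_R\cap V_M$. The hypothesis on
$\pi(\cA'|Y)$ is used only in subsection \ref{sec:concl}.

\subsection{Estimates for the forward map}

\begin{lem}\label{lem:pde}
Let $x=\xo+w$, where $w$ lies in the complexification of $V_M$ and $\|w\|_\infty\le\beta\delta$. Let
$q$ be a trigonometric polynomial field of degree at most $\ell$. Then
\begin{align*}
\|r(w)\|_\infty&\prec\|w\|_\infty^2,&
|\langle q,\mathrm Dr(w)\xi\rangle|&\prec\|q\|_\infty\|w\|_\infty\|\xi\|_{L^1},\\
\|\mathrm Dr(w)\xi\|&\prec\|w\|_\infty\|\xi\|,&
|\langle q,\mathrm D^2r(w)[\xi,\xi']\rangle|&\prec\|q\|_\infty\|\xi\|\,\|\xi'\| .
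\end{align*}
\end{lem}

\begin{proof}
For every small $\gamma>0$ we have $\|x-\bar x\|_{C^\gamma}\lesssim M^\gamma/\beta\to0$. So $x$ and
$\xo$ lie well inside a fixed complex $C^\gamma$ ball about $\bar x$ on which $g$ and $\cS$ are
holomorphic and bounded. Cauchy's estimates in that ball give the two bounds on the left, with
$\|w\|_{C^\gamma}$ in place of $\|w\|_\infty$.

By \eqref{eq:der} and the symmetry of $\cS_x$,
$\langle q,\mathrm Dg(x)\xi\rangle=\int\xi\,e^xg(x)\cdot\cS_xq$. The function $e^xg(x)\cdot\cS_xq$ is
holomorphic in $x$, and its maximum norm is $\lesssim\|q\|_{C^\gamma}$. This gives the first bound on
the right, with $C^\gamma$ norms of $q$ and $w$. For the last bound, move $\cS_x$ onto $q$ in the
second line of \eqref{eq:der} and use the Cauchy--Schwarz inequality.

Bernstein's inequality replaces the $C^\gamma$ norms by maximum norms at the price of a factor
$n^{C\gamma}$, and $\gamma$ is arbitrarily small.
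\end{proof}

\begin{lem}\label{lem:prec}
Put $\mathsf t(\xi)=\|P_0^{1/2}\Pi_\ell T\xi\|$. For $\xi\in V_M$,
\[
Q(\xi)\lesssim\|\xi\|_s^2+\mathsf t(\xi)^2\lesssim Q(\xi),\qquad
\lambda\|\xi\|^2\lesssim Q(\xi),\qquad\|\xi\|_\infty^2\lesssim K^{-2\nu}Q(\xi).
\]
\end{lem}

\begin{proof}
Let $a=e^{\xo}$. We have $\|g(\xo)-g(\bar x)\|_\infty\to0$ and
$\Gamma(aT\xi)=-\Gamma(a\xi g(\xo))$. As $\bar x\in\Theta_R$, it follows that
$\|\xi\|\lesssim\|T\xi\|\lesssim\|\xi\|$ on $L^2$.

Differentiating \eqref{eq:pde} gives $\partial g(\xo)=\cS_{\xo}(g(\xo)\partial a+\partial F)$. By the
Schauder and Bernstein inequalities, $a$ and $ag(\xo)$ have Lipschitz constants $\prec K\delta$, and
so at most $k_0$. Let $\mathcal T_z$ denote translation by $z$. From \eqref{eq:res} and
\eqref{eq:der}, the operator $B=T$ satisfies
\begin{equation}\label{eq:class}
\|B\|_{\rm op}\lesssim1,\qquad\|\mathcal T_zB\mathcal T_{-z}-B\|_{\rm op}\lesssim k_0|z|
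\end{equation}
on $L^2$. Property \eqref{eq:class} is preserved by adjoints, products and uniformly bounded inverses.
So it also holds for the left inverse $(T^*T)^{-1}T^*$.

By difference quotients, \eqref{eq:class} implies that $B$ is bounded in the norm
$(k_0^2\|\xi\|^2+\|\nabla\xi\|^2)^{1/2}$. Applying this to $B^*$ shows that $B$ is bounded in the dual
norm $\|\cdot\|_-$. Hence
\[
\|\xi\|_-\lesssim\|T\xi\|_-\lesssim\|\xi\|_- .
\]
Since $\mathsf t(\xi)=\sigma^{-1}\|\Pi_\ell T\xi\|_-$ and $\ell\ge K$, we obtain
\begin{equation}\label{eq:two}
\mathsf t(\xi)\lesssim\sigma^{-1}\|\xi\|_-\lesssim\mathsf t(\xi)+K^s\|\xi\| .
\end{equation}

Fix $c>0$ and split $\xi$ at the frequency $2\pi|k|=cK/2$. As $k_0=o(K)$ and $\sigma^{-1}=K^{s+1}$,
\[
K^s\|\xi\|\le c\,\sigma^{-1}\|\xi\|_-+C_c\|\xi\|_s .
\]
This is the second claim. Inserting it in \eqref{eq:two} with $c$ small gives the first. The third
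follows from the Cauchy--Schwarz inequality and
$\sum_k(K^{2s}+|k|^{2s})^{-1}\lesssim K^{-2\nu}$.
\end{proof}

\subsection{Convexity and smoothness}

\begin{lem}\label{lem:convex}
For all $x,\xi\in V_M$ we have
$Q(\xi)\lesssim\mathrm D^2\widetilde U(x)[\xi,\xi]\lesssim k_0^2Q(\xi)$.
\end{lem}

\begin{proof}
A dot denotes differentiation in the direction $\xi$, and $\mathsf t=\mathsf t(\xi)$. The field
$\bar h=[h]_{4\delta,M}$ has derivatives
\[
\dot{\bar h}=I_M\big(\chi'(h/4\delta)\xi\big),\qquad
\ddot{\bar h}=(4\delta)^{-1}I_M\big(\chi''(h/4\delta)\xi^2\big).
\]
So $\|\bar h\|_\infty\prec\delta$, $\|\dot{\bar h}\|\le\|\xi\|$ and
$\|\ddot{\bar h}\|_{L^1}\prec\delta^{-1}\|\xi\|^2$. The chain rule and Lemma \ref{lem:pde} give, for
every $h$,
\begin{equation}\label{eq:rbar}
\|\bar r\|_\infty\prec\delta^2,\qquad\|\dot{\bar r}\|\prec\delta\|\xi\|,\qquad
|\langle q,\ddot{\bar r}\rangle|\prec\|q\|_\infty\|\xi\|^2 .
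\end{equation}
Also $\ddot\rho=0$, and $\|P_0\dot\rho\|\lesssim\lambda^{1/2}(\beta\delta)^{-1}\mathsf t$ by
\eqref{eq:mult}.

The first two terms of \eqref{eq:sur} contribute $\|\xi\|_s^2+\mathsf t^2$, which is comparable to
$Q(\xi)$ by Lemma \ref{lem:prec}. By \eqref{eq:rbar}, the second derivative of the third term has
modulus
\[
\prec b\|\xi\|^2+\|P_0\dot\rho\|\,\delta\|\xi\|+b^{-1}\|P_0\dot\rho\|^2\delta^2
\lesssim\beta^{-1}\big(\lambda\|\xi\|^2+\mathsf t^2\big).
\]
That of the fourth term is
$\langle\dot{\bar r},P_0\dot{\bar r}\rangle+\langle P_0\bar r,\ddot{\bar r}\rangle$, whose modulus is
$\prec\beta^{-2}\lambda\|\xi\|^2$.

The second derivative of the last term has two parts. The first is $\langle q,\ddot{\bar r}\rangle$,
with
\[
q=\sum_iB_i\big[B_i(\rho+\bar r)\big]_{c_i,\ell}.
\]
Because of the clipping and \eqref{eq:mult}, $\|q\|_\infty\prec b$ however large the residual is. So
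this part has modulus $\prec\beta^{-1}\lambda\|\xi\|^2$. By Lemma \ref{lem:prec}, the three errors
found so far are $o(Q(\xi))$.

The second part is a sum of grid averages of $(B_i(\dot\rho+\dot{\bar r}))^2$, with weights
$\chi'\in[0,1]$. It is nonnegative. Since $P\lesssim k_0^2P_0$, it is at most
\begin{equation}\label{eq:gn}
\|P^{1/2}(\dot\rho+\dot{\bar r})\|^2\lesssim
k_0^2\big(\mathsf t^2+\lambda(\beta\delta)^{-2}\|\dot{\bar r}\|^2\big)\lesssim k_0^2Q(\xi).
\end{equation}
Both bounds follow.
\end{proof}

\begin{lem}\label{lem:smooth}
Parts (a) and (c) of Assumption \ref{ass:hmc} hold for $\Phi$ and $\cA$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:convex}, $\beta I\lesssim\nabla^2\Phi\lesssim\beta k_0^2I$. This gives (a).

For (c), let $\Lambda$ be the set of linear functionals which appear in
\[
|w|_\Lambda=\max\Big\{\frac{\|w\|_{\bbG_M}}{\delta},\
\frac{\|P\Pi_\ell Tw\|_{\bbG_\ell}}{k_0^2\lambda}\Big\}.
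\]
By Lemma \ref{lem:prec} and \eqref{eq:level}, the first entry is $\lesssim\beta^{-1}Q(w)^{1/2}$. By
the Cauchy--Schwarz inequality in frequency and \eqref{eq:noise},
\[
\|P\Pi_\ell Tw\|_\infty\prec\sigma^{-1}\ell^{D/2-1}\|P^{1/2}\Pi_\ell Tw\|
\lesssim\lambda\beta^{-2}k_0\,Q(w)^{1/2}.
\]
So every functional in $\Lambda$ has norm at most one in the coordinates $\theta$.

Let $x=\xo+h\in\cA$. Then $\|h\|_\infty\prec\delta$. Since
$P\mathsf e=P_0\rho+P_0r+\sum_iB_i(B_i\mathsf e)$, we also have $\|P\mathsf e(x)\|_\infty\prec b$.
The function $U(x+w)$ is holomorphic on the complex ball $|w|_\Lambda\le1$. On that ball
\[
P\mathsf e(x+w)=P\mathsf e(x)+P\Pi_\ell Tw+P\big(r(h+w)-r(h)\big),
\]
and this field has maximum norm $\prec b+k_0^2\lambda+\sigma^{-2}\delta^2\lesssim k_0^2\lambda$. For
real $\xi$,
\[
\mathrm D^2U(x+w)[\xi,\xi]=\|\xi\|_s^2+\langle\dot{\mathsf e},P\dot{\mathsf e}\rangle
+\big\langle P\mathsf e(x+w),\mathrm D^2r(h+w)[\xi,\xi]\big\rangle .
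\]
We bound the middle term as in \eqref{eq:gn}, and the last by Lemma \ref{lem:pde}. The modulus of the
sum is $\prec k_0^2Q(\xi)$. In the coordinates $\theta$, the Hessian of $U$ therefore has norm at most
$\kappa$ on the ball. Cauchy's estimates give (c) with $C_k=k^k$, because $\widetilde U=U$ near $x$.
\end{proof}

\subsection{Conclusion of the proof}\label{sec:concl}

\noindent\textbf{Part (i).} The function $\mathsf G$ is $n^C$-Lipschitz. Apply \eqref{eq:poin} with
$q=2$ to $\min\{1,(2-2\mathsf G)_+\}$, which equals $1$ on $\cA'$ and $0$ off $\cA$. This gives
\[
\widetilde\pi(\cA')\,\widetilde\pi(\cA^c)\le n^C\,\widetilde\pi(\cA\setminus\cA').
\]
The measures $\widetilde\pi$ and $\pi(\cdot|Y)$ are proportional on $\cA$, so
$\widetilde\pi(\cA\setminus\cA')\le2\epsilon_n\widetilde\pi(\cA')$. Hence $\widetilde\pi(\cA^c)$ is
negligible. This proves (i), and also Assumption \ref{ass:hmc}(b).

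\medskip\noindent\textbf{Part (ii).} By Lemmas \ref{lem:prec} and \ref{lem:convex}, each value $x(z)$
has Gaussian concentration on the scale $K^{-\nu}$ under $\widetilde\pi$. Take a union bound over
$z\in\bbG_M$ and use (i).

\medskip\noindent\textbf{Part (iii).} The set $\cA'$ lies in $\{|\theta|\le n^C\}$ and carries most of
the mass of $\widetilde\pi$. Strong convexity gives $\bbE|\theta-\arg\min\Phi|^2\le d$. Therefore
$|\arg\min\Phi|\le n^C$. As $\cA'$ is not empty, we also have $\|Y\|\le n^C$. In view of Lemma
\ref{lem:smooth}, it remains to evaluate the gradient.

Let $\bar M=\max\{M,L\}$. By \eqref{eq:der}, $\nabla\widetilde U$ is obtained from $O(\log n)$
Fourier multipliers and pointwise operations, and from $O(1)$ applications of $\cS_x$ with
$x\in\{\xo,\xo+\bar h\}$. Each application has the form $\cS_xG$, where
\begin{equation}\label{eq:band}
\|\nabla^kG\|_\infty\le C_k\bar M^k\,n^C(1+|\theta|)\qquad\text{for all }k,
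\end{equation}
with $C$ independent of $k$. Indeed, $a=e^x$ satisfies $\|\nabla^ka\|_\infty\le C_kM^k$ by
Bernstein's inequality. Differentiating the equation for $\cS_xG$, and using the energy estimate
inductively and then Sobolev embedding, shows that $\cS_x$ preserves \eqref{eq:band}. In the same way
\begin{equation}\label{eq:bandg}
\|\nabla^kg(x)\|_\infty\le C_kM^{k+D},
\end{equation}
so multiplication by $ag(x)$ preserves \eqref{eq:band} too.

Let $M'=\lceil\beta\bar M\rceil$. A field which satisfies \eqref{eq:band} is interpolated on
$\bbG_{M'}$ with an error that is a negligible multiple of $1+|\theta|$. Let $a_+$ be the maximum of
$a$ on this grid. The field $Z=\cS_xG$ solves
\[
Z=\Gamma\big((1-a/a_+)Z-G/a_+\big).
\]
We iterate this equation on $\bbG_{M'}$, as in \cite{MSu}. The discrete iteration contracts in $L^2$
by a fixed factor, because $\Gamma$ is a projection and $\|x\|_\infty\le R+1$. The interpolant of $Z$
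is a fixed point up to interpolation errors. Thus $\lceil\beta\rceil$ iterations give the accuracy
required in Assumption \ref{ass:hmc}(d).

The remaining operations are linear, or are clipped, and amplify errors by at most $n^C$. With the
fast Fourier transform the cost is $O(N\beta^{D+2})$. \qed

\subsection{Gradient data}\label{sec:grad}

For gradient data take $\sigma=K^{-s}$, and replace the exponent $D/2-1$ in \eqref{eq:level} and
\eqref{eq:noise} by $D/2$. Put
\[
\hat g=E+Y_1,\quad\mathsf e(x)=\Pi_\ell\nabla u(x)-Y,\quad P=P_0=\lambda I,\quad
Q(\xi)=\|\xi\|_s^2+\lambda\|\xi\|^2,\quad\kappa=\beta^2 .
\]
There are no operators $B_i$. The bound on $P_0$ in \eqref{eq:mult} holds because $\beta\delta\le1$.
The noise in $\hat g$ is again $\prec K^{-\nu}$, and
$\|P_0\mathsf e(\xd)\|_\infty\prec\sigma^{-1}\ell^{D/2}\le b/\beta$. So Lemmas
\ref{lem:pilot}--\ref{lem:swap} hold as before.

For Lemma \ref{lem:prec}, property \eqref{eq:class} gives
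$\|\nabla T\xi\|\lesssim k_0\|\xi\|+\|\nabla\xi\|$. Hence
\[
\|\xi\|\lesssim\|\Pi_\ell T\xi\|+K^{-1}\big(k_0\|\xi\|+\|\nabla\xi\|\big).
\]
Here $k_0=o(K)$. Since $s>1$, we have $K^{-1}\|\nabla\xi\|\le c\|\xi\|+C_cK^{-s}\|\xi\|_s$ for any
$c>0$. The lemma follows.

The last term of \eqref{eq:sur} is absent, so Lemma \ref{lem:convex} holds without the factor $k_0^2$.
In Lemma \ref{lem:smooth} take $|w|_\Lambda=\|w\|_{\bbG_M}/\delta$. On the complex unit ball we have
$\|P\mathsf e(x+w)\|_\infty\prec b+\lambda\delta\le\lambda$ and
$\|P^{1/2}\dot{\mathsf e}\|^2\lesssim\lambda\|\xi\|^2$. So that lemma also holds without $k_0^2$.

The other arguments are unchanged. Each level now uses $O(\beta^3)$ gradients, which gives
$\vartheta=0$.

\appendix

\section{Proofs relating to Theorem \ref{thm:hmc}}\label{app:hmc}

Consider the dynamics $\dot\theta=\kappa^{-1/2}v$, $\dot v=-\kappa^{-1/2}\nabla\Phi(\theta)$, so that
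$\ddot\theta=-\mathsf F(\theta)$. Let $\cL$ denote differentiation along it. The flow preserves
$\mu\otimes N(0,I)$, and all $L^q$ norms in the next two lemmas refer to this measure. Exponents $C$
in $n^C$ do not depend on $p$ unless indicated.

For large $C'$, the set $Z=\{\theta\in\cA',\ |\theta|+|v|\le n^{C'}\}$ has a complement of negligible
measure. Let $\zeta=(1-2n^C\mathrm{dist}(\cdot,Z))_+$, with $C$ as in Assumption \ref{ass:hmc}(b).
This Lipschitz function has compact support in $\cA\times\bbR^d$, and $\nabla\zeta=0$ almost
everywhere on $Z$. On $\cA\times\bbR^d$ define the time derivatives $a_k=\cL^k\theta$.

\begin{lem}\label{lem:time}
For every $k\ge1$ and $q\ge2$ we have $\sup_{|l|\le1}\|\zeta\,l\cdot a_k\|_{L^q}\prec1$.
\end{lem}

\begin{proof}
Let $\mathsf J_k$ be the Jacobian of $a_k$ with respect to $(\theta,v)$. Then $\mathsf J_0$ and
$\mathsf J_1$ have norm at most one. Differentiating the variational equation in time gives
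\[
\mathsf J_k=-\sum_{i=0}^{k-2}\binom{k-2}{i}(\cL^i\nabla\mathsf F)\,\mathsf J_{k-2-i},\qquad k\ge2 .
\]
For $i\ge1$, the matrix $\cL^i\nabla\mathsf F$ is a finite sum of terms
$\kappa^{-1}\mathrm D^j(\nabla^2\Phi)[a_{i_1},\dots,a_{i_j}]$, with $i_1,\dots,i_j\ge1$ summing to $i$.
Assumption \ref{ass:hmc}(a) and (c) therefore give
\begin{equation}\label{eq:jac}
\|\mathsf J_k\|_{\rm op}\le C_k\Big(1+\max_{1\le i\le k-2}|a_i|_\Lambda\Big)^k .
\end{equation}
Since $a_{k+1}=\kappa^{-1/2}\mathsf J_k(v,-\nabla\Phi)$, induction shows that $a_k$ and
$\mathsf J_k$ are bounded by $n^{C_k}$ on the support of $\zeta$. Contributions from $Z^c$ to the
norms below are thus negligible.

Suppose the lemma holds for all indices below $k$. For $i<k$ and every $q'\ge q$,
\[
\|\zeta|a_i|_\Lambda\|_{L^q}\le|\Lambda|^{1/q'}\max_{l\in\Lambda}\|\zeta\,l\cdot a_i\|_{L^{q'}} .
\]
The left side is therefore $\prec1$. By \eqref{eq:jac}, the function $f=\zeta\,l\cdot a_k$ satisfies
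$\|\nabla f\|_{L^q}\prec1$.

By invariance, $\bbE\,\cL(\zeta\,l\cdot a_{k-1})=0$. So
$\bbE f=-\bbE[(l\cdot a_{k-1})\cL\zeta]$, which is negligible. Inequality \eqref{eq:poin} completes
the induction.
\end{proof}

The map $\mathsf F$ is $1$-Lipschitz, so the equations in step (ii) of Algorithm \ref{alg:hmc} form a
contraction with factor $O(\tau^2)$. Let $\Psi(\theta,v)$ be the value of $\theta^+$ when they are
solved exactly.

\begin{lem}\label{lem:local}
Let $\theta(t)$ be the exact trajectory. Then
$\|\Psi(\theta,v)-\theta(\tau)\|_{L^2}\prec\sqrt d\,\tau^p$.
\end{lem}

\begin{proof}
Let $\mathsf E$ be the maximum error on $[0,\tau]$ when $t\mapsto\mathsf F(\theta(t))$ is interpolated
at the points $t_i\tau$. The exact trajectory satisfies the equations in steps (ii) and (iii) up to
errors $\tau^2\mathsf E$. Hence $|\Psi-\theta(\tau)|\lesssim\mathsf E$.

Along a trajectory, the time derivative of $\zeta$ is at most $n^C\mathbf 1_{Z^c}$ in modulus at
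almost every time. By stationarity, the event that $\zeta\ge\frac12$ throughout $[0,\tau]$ has a
complement of negligible probability. On this event the trajectory is smooth and
$\mathsf F(\theta(t))=-a_2$. Taylor's formula gives
\[
\mathsf E\lesssim\tau^{p-1}\int_0^\tau(\zeta|a_{p+2}|)(\theta(t),v(t))\,dt .
\]
By stationarity and Lemma \ref{lem:time}, the right side has $L^2$ norm $\prec\sqrt d\,\tau^p$. On the
complement we use $\mathsf E\lesssim|\mathsf F(\theta)|+|v|$, whose $L^4$ norm is at most $n^C$.
\end{proof}

The next lemma is a discrete form of the contraction estimate in \cite{CV}.

\begin{lem}\label{lem:contr}
$|\Psi(\theta,v)-\Psi(\theta',v)|\le(1-\tau^2/(8\kappa))\,|\theta-\theta'|$.
\end{lem}

\begin{proof}
Put $w=\theta-\theta'$, $w_k=\theta_k-\theta_k'$ and
$G_k=\mathsf F(\theta_k)-\mathsf F(\theta_k')$. Then $w=w_k+\tau^2\sum_i\alpha_{ki}G_i$, and so
$|w_k|=(1+O(\tau^2))|w|$. Assumption \ref{ass:hmc}(a) gives both $w_k\cdot G_k\ge|G_k|^2$ and
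$w_k\cdot G_k\ge|w_k|^2/\kappa$. As the $\alpha_k$ are positive, for large $n$ we obtain
\begin{align*}
\Big|w-\tau^2\sum_k\alpha_kG_k\Big|^2
&\le|w|^2-2\tau^2\sum_k\alpha_k\,w_k\cdot G_k+C_p\tau^4\sum_k|G_k|^2\\
&\le|w|^2-\tau^2\sum_k\alpha_k\,w_k\cdot G_k
\le\Big(1-\frac{\tau^2}{4\kappa}\Big)|w|^2 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hmc}]
Couple the algorithm with a chain which starts from $\mu$, uses the same velocities, and follows the
exact flow. That chain is stationary. Let $\mathsf d_k$ be the $L^2$ distance between the two after
$k$ steps, so that $\mathsf d_0\le n^C$.

Truncating the fixed point iteration and using inexact gradients changes $\Psi(\theta,v)$ by
$O(\tau^{2p}(n^C+|\theta|+|v|))$. Lemmas \ref{lem:local} and \ref{lem:contr} give
\[
\mathsf d_{k+1}\le\big(1-\tau^2/(8\kappa)+O(\tau^{2p})\big)\mathsf d_k+O(n^C\tau^p).
\]
For large $p$, the distance after $\lceil\kappa\beta\rceil$ steps is therefore $O(n^C\tau^p)$.

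Add $\varsigma v'$ to both chains. Their laws are then within $O(n^C\tau^p/\varsigma)$ in total
variation, which is $O(n^{-A})$ for large $p$. Finally, translating $\mu$ by $w$ changes it by at most
$|w|\,\bbE|\nabla\Phi|\le|w|\sqrt{\kappa d}$ in total variation. So the added noise changes $\mu$ by at
most $\varsigma d\sqrt\kappa=n^{-A}$.
\end{proof}

\section{Stability results}\label{app:stab}

We prove Proposition \ref{prop:stab}. The use of several solutions to make a linearized problem
elliptic is familiar from hybrid imaging \cite{KS}.

\begin{lem}\label{lem:fred}
Suppose the $g_i$ are continuous and span $\bbR^D$ at every point. Then $h\mapsto\Gamma(hg)$ has
closed range and a finite dimensional kernel in $L^2$. In particular, it is bounded below if it is
injective.
\end{lem}

\begin{proof}
Choose continuous functions $c_{ik}$ with $\sum_ic_{ik}g_i=e_k$. The commutator of $\Gamma$ with
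multiplication by a Fourier mode is compact, since differences of the symbol of $\Gamma$ tend to zero
at infinity. By uniform approximation the same holds for every continuous multiplier. Modulo compact
operators applied to $h$, we therefore have
\[
\sum_{i,k}c_{ik}\,e_k\cdot\Gamma(hg_i)=\sum_ke_k\cdot\Gamma(he_k)=h-\int h .
\]
So the operator has a left inverse modulo compact operators.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}(a)]
Let $a=e^x$. We first show that $g_1$ and $g_2$ are linearly independent everywhere. This is
essentially due to Alessandrini and Nesi \cite{AN}, and we recall the argument.

For $E\ne0$ let $\phi=E\cdot z+u$ on $\bbR^2$, where $u$ solves \eqref{eq:pde} with zero source. Let
$\psi$ satisfy $\nabla\psi=a(-\partial_2\phi,\partial_1\phi)$. The map $f=\phi+\mathrm i\psi$ solves
\[
\partial_{\bar z}f=\frac{1-a}{1+a}\,\overline{\partial_zf},
\]
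and its Jacobian is $a|\nabla\phi|^2$. It is the sum of a periodic map and a linear map of determinant
$\int_\bbT a|\nabla\phi|^2>0$. So $f$ is a proper quasiregular map of degree one, and it is a
homeomorphism by the Sto\"ilow factorization. A homeomorphic solution of a uniformly elliptic Beltrami
equation with H\"older continuous coefficients has an everywhere positive Jacobian
\cite[Theorem 1.1]{ACFJK}. Hence $\nabla\phi$ never vanishes, for any $E\ne0$.

By Lemma \ref{lem:fred} it remains to prove injectivity. Suppose $\nabla\cdot(hg_i)=0$ for $i=1,2,3$,
and write $h=a\xi$. For $i=1,2$ let $\psi_i\in C^1$ and $w_i\in H^1_{\rm loc}$ be stream functions of
$ag_i$ and $hg_i$. Then $\nabla w_i=\xi\nabla\psi_i$. The pair $(\psi_1,\psi_2)$ is a local $C^1$
coordinate system, in which
\[
\partial_2w_1=\partial_1w_2=0,\qquad\xi=\partial_1w_1=\partial_2w_2 .
\]
So $\xi$ is locally constant, and hence constant. The third experiment gives
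$0=\nabla\cdot(\xi ag_3)=-\xi\mathsf f$, and thus $\xi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}(b)]
For smooth $\phi$ we have $\nabla\phi=\cS_x(-e^x\nabla\phi)$. Approximate $e^x\nabla\phi$ in
$C^{t_0/2}$ by trigonometric polynomials. This shows that $\nabla\phi$ is a uniform limit of finite
linear combinations of the $g_i$. By compactness, finitely many $g_i$ span $\bbR^D$ at every point.
So Lemma \ref{lem:fred} applies for large $m$.

The kernels are then finite dimensional and decrease with $m$, so they eventually equal their
intersection. An element $h$ of the intersection satisfies $\int h\,\nabla\phi\cdot\nabla\psi=0$ for
all smooth $\phi,\psi$. Every frequency can be written as $k+k'$ with $k\cdot k'\ne0$. Taking Fourier
modes for $\phi$ and $\psi$ gives $h=0$.
\end{proof}

\section{Proof of Corollary \ref{cor:reg}}\label{app:reg}

Let $\omega>0$ be small. In case (b) take $M=\lceil n^{1/(2+2\nu)+\omega}\rceil$. In both cases take
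$L=\lceil Mn^\omega\rceil$. Assumption \ref{ass:res} holds: in (a) the exponent $\varrho$ is close to
$1$, and in (b) it is close to $1+D/(2+2\nu)$. The cost in Theorem \ref{thm:main} is
\[
n^{(D+2-2\bar\nu)/(D+2+2\nu)+O(\omega)}\quad\text{in (a)},\qquad
n^{D/(2+2\nu)+O(\omega)}\quad\text{in (b)}.
\]
Both are $o(n)$. In particular $n^{1/D}>2L$.

Let $\mathsf P$ be the joint law of $(\xd,y)$. Let $\mathsf P'$ be the law obtained when $u(\xd)$ is
replaced by $\Pi_Lu(\Pi_M\xd)$. Under $\mathsf P'$, the discrete Fourier coefficients of $y$ at the
frequencies $0<|k|_\infty\le L$ are sufficient. They are exactly the pressure data of Section
\ref{sec:problem} for $\Pi_M\xd$. The remaining modes of $\xd$ keep their prior law under the
posterior. Theorem \ref{thm:main} and \eqref{eq:p0} therefore prove the claim under $\mathsf P'$.

The expected error of a sampler is the total variation distance between the laws of $(\hat x,y)$ and
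$(\xd,y)$. Passing from $\mathsf P'$ to $\mathsf P$ changes it by at most
$2\|\mathsf P-\mathsf P'\|_\TV$. It is thus enough to show that the root mean square of
$u(\xd)-\Pi_Lu(\Pi_M\xd)$ over the grid is $o(n^{-1/2})$ in probability.

Write $x=\xd$ and $x_M=\Pi_Mx$. When $\|x_M\|_\infty$ is bounded, \eqref{eq:bandg} shows that
$\|u(x_M)-\Pi_Lu(x_M)\|_\infty$ is negligible. This settles (a).

In case (b) let $w=u(x)-u(x_M)$, so that $\nabla w=\cS_x((e^x-e^{x_M})g(x_M))$. For small $t>0$, the
$C^{1+t}$ norms of $x$ and $x_M$ are bounded in probability, and we restrict to an event on which they
are bounded. By the Schauder estimates, $e^x$ and $e^{x_M}g(x_M)$ are then uniformly Lipschitz.
Duality and $H^2$ regularity give
\[
\|w\|\lesssim\|(e^x-e^{x_M})g(x_M)\|_{H^{-1}}
\lesssim\|x-x_M\|_{H^{-1}}+\|x-x_M\|_\infty^2\prec M^{-1-\nu}.
\]
Also $\|\nabla w\|_\infty\lesssim\|x-x_M\|_{C^\gamma}$ for every small $\gamma>0$, so
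$\|\nabla w\|_\infty\prec M^{-\nu}$. The root mean square of $w$ over the grid is therefore
\[
\lesssim\|w\|+n^{-1/D}\|\nabla w\|_\infty\prec M^{-1-\nu}\le n^{-1/2-\omega}.
\]
This proves (b). \qed

\end{document}
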